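# Mordell–Lang and $abc$ for abelian varieties, with bounds independent of the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known uniform bounds in the Mordell–Lang theorem depend on the degree of the subvariety, and Vojta's $abc$ inequality carries an error $\varepsilon h$. We remove both dependences for complex abelian varieties. For a subvariety of general type, we bound the number of cosets in the Mordell–Lang theorem in terms of the dimension, the canonical volume and the rank alone. In particular, the geometric genus of a curve bounds its torsion points and its multiplicities in every abelian variety. We then bound the total order of tangency between a curve of given genus and a divisor, independently of the degree of the curve, and we determine the exceptional set exactly. It follows that Vojta's inequality, truncated at level one, holds with $\varepsilon=0$ for a constant abelian variety over a function field if and only if the abelian variety has no isogeny factor which is the square of an elliptic curve. The arithmetic input is the recently obtained Zilber–Pink theorem.

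**Contents**

§1. Introduction

§2. Unlikely intersections and bounded collections

§3. Uniformity over all maps to abelian varieties

§4. Mordell–Lang in terms of the canonical volume

§5. The exceptional set of a divisor

§6. Tangencies and the $abc$ inequality with $\varepsilon=0$

## §1. Introduction

A curve of genus $g\geq2$ in its Jacobian meets a subgroup of rank $r$ in at most $c(g)^{1+r}$ points. This answer to Mazur's question is due to Dimitrov–Gao–Habegger ([DGH]) and Kühne ([Ku]). Gao–Ge–Kühne ([GGK]) extended it to any subvariety $X$ of a polarized abelian variety $A$, with a constant depending on the degree of $X$.

The degree, however, is not an invariant of $X$. Already a curve of geometric genus three can have arbitrarily large degree in an abelian surface. Passing to the Jacobian does not help, because the inverse image of a subgroup of finite rank then has infinite rank. So these theorems do not say whether the geometric genus bounds the number of torsion points on a curve, or even the number of its branches through one point.

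The degree also enters the $abc$ problem. For a reduced divisor $D\subset A$ and a curve $C$, Vojta's conjecture ([Vo]) concerns the inequality
$$\deg f^*D\leq \#f^{-1}(D)+\varepsilon\deg f+O(1)\tag{1.1}$$
for maps $f:C\to A$ whose image is not contained in a proper closed exceptional set. Buium ([Bu]) and Noguchi–Winkelmann ([NW]) bounded each single multiplicity of $f^*D$. For inequalities with an error $\varepsilon\deg f$ and the related gcd estimates, see Yamanoi ([Ya]) in Nevanlinna theory, Corvaja–Zannier ([CZ]) for tori, and G. Gao ([Ga]) and [Un] for abelian varieties over function fields. To take $\varepsilon=0$, one must bound the *number* of multiple points of $f^*D$, which these results do not do.

We solve both problems by one method. All maps from a given variety to abelian varieties factor through its Albanese variety, so we fix the source and let the map vary. In §3 we prove a dichotomy which is uniform over all such maps. It gives the following at once (see Theorems 4.2.1 and 4.3.1).

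*If $X\subset A$ is of general type and $\Gamma\subset A$ has finite rank, then $X\cap\Gamma$ is covered by cosets contained in $X$, whose number is bounded in terms of $\dim X$, the canonical volume of $X$, and the rank of $\Gamma$.*

Over a number field, the number of rational points of a curve is therefore bounded by its genus and the Mordell–Weil rank of any one quotient of its Jacobian of dimension at least two.

For (1.1) there are two further difficulties. The first is that tangency involves the derivative of $f$. We treat this derivative as a free complex parameter, so that tangency becomes incidence with a member of one algebraic family. A foliation argument then shows that many tangencies can only come from a multiple component of the restriction of $D$ to a coset. Let $\Sigma(D)$ be the union of $D$ and of the cosets on which $D$ is not reduced. We obtain the following (see Theorem 6.2.1).

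*If $D$ is ample, $n=\dim A$ and $f(C)\not\subset\Sigma(D)$, then $\deg f^*D-\#f^{-1}(D)$ is bounded in terms of $n$, $D^n$ and the genus of $C$.*

No smaller exceptional set will do. The second difficulty is that $\Sigma(D)$ is a countable union of closed sets. In §5 we show that only elliptic curves prevent this union from being finite. This decides exactly for which $A$ the inequality (1.1) holds with $\varepsilon=0$, also for non-constant divisors (see Theorem 6.3.1).

Our arithmetic input is the Zilber–Pink conjecture, whose proof is given in the recent preprints [OA1] for abelian varieties and [OA2] for mixed Shimura varieties. We use them as black boxes and have not checked their proofs. The statement we need is Theorem 2.1.1. For a fixed function field, the inequality with $\varepsilon=0$ depends on [OA1] but not on [OA2]. Our constants are not explicit, we do not claim exponential dependence on the rank, and we do not treat non-constant abelian varieties in (1.1).

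The use of fibre powers to obtain uniformity goes back to Caporaso–Harris–Mazur ([CHM]) and Scanlon ([Sc]). The closest precedent for §3 is Stoll's deduction of Mazur's uniformity from Pink's conjecture ([St]), and the slicing step is the one used in [DGH] and [GGK]. The reduction of multiple zeros to common zeros by differentiation is familiar from [CZ].

## §2. Unlikely intersections and bounded collections

(2.1) Unless stated otherwise, we work over $\mathbb C$ with the Zariski topology. Abelian schemes are assumed projective. A *coset* is a translate of an abelian subvariety. For an irreducible subvariety $X$ of an abelian variety, $\langle X\rangle$ denotes the smallest coset containing $X$. It is a translate of the abelian subvariety generated by $X-X$. The *rank* of an abelian group $\Gamma$ is $\dim_{\mathbb Q}\Gamma\otimes\mathbb Q$.

Let $\mathcal G\to S$ be an abelian scheme over a smooth irreducible variety. Denote by $\mathcal G^{[>e]}$ the set of complex points lying in an algebraic subgroup of codimension $>e$ of their fibre. Call an irreducible closed subvariety $V\subset\mathcal G$ *generating* if it dominates $S$ and its geometric generic fibre lies in no proper algebraic subgroup of the geometric generic fibre of $\mathcal G$.

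**Theorem 2.1.1.** (Zilber–Pink; [OA2], [Pi]) *If $S$, $\mathcal G$ and $V$ are defined over $\overline{\mathbb Q}$ and $V$ is generating, then $V\cap\mathcal G^{[>\dim V]}$ is not dense in $V$.*

This is Conjecture 6.1 of [Pi] for abelian schemes. By [Pi, Theorem 6.3], it follows from the Zilber–Pink conjecture for mixed Shimura varieties, applied to the image of $V$ in a universal abelian variety. We make no use of effectivity.

Over $\mathbb C$, the following weak form is enough for us.

**Corollary 2.1.2.** *Suppose that $S$, $\mathcal G$ and the generating subvariety $V$ are defined over a finitely generated extension $F\subset\mathbb C$ of $\overline{\mathbb Q}$ of transcendence degree $\tau$. Then $V\cap\mathcal G^{[>\dim V+\tau]}$ is not dense in $V$.*

*Proof.* Spread out the data to $\widetilde V\subset\widetilde{\mathcal G}\to\widetilde S$ over a $\overline{\mathbb Q}$-variety with function field $F$. Then $\widetilde V$ is generating, of dimension $\dim V+\tau$. The set $\widetilde V\cap\widetilde{\mathcal G}^{[>\dim\widetilde V]}$ is stable under $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$. By Theorem 2.1.1, its closure is therefore a proper closed subset of $\widetilde V$ defined over $\overline{\mathbb Q}$. Such a subset does not contain the generic fibre $V$. ∎

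(2.2) Consider pairs $(G,Z)$, where $G$ is an abelian variety and $Z\subset G$ is closed. A collection of pairs is *bounded* if there are a scheme $T$ of finite type, an abelian scheme $\mathcal G\to T$ and a closed subset $\mathcal Z\subset\mathcal G$ such that each pair is isomorphic to a fibre $(G_t,Z_t)$. A finite union of bounded collections is bounded.

We use two standard consequences of generic flatness and Noetherian induction.

(B1) In a bounded collection, the number of irreducible components of $Z$ is bounded. These components occur as fibres of finitely many flat families with geometrically integral fibres.

(B2) In a bounded collection of pairs $(G,W)$ with $W$ irreducible of positive dimension, one can choose ample divisors $W'\subset W$ so that the pairs $(G,W')$ form a bounded collection. Indeed, take the hyperplane sections for a relative projective embedding.

## §3. Uniformity over all maps to abelian varieties

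(3.1) Let $G$ be an abelian variety and $r\geq0$. An *$r$-datum* on $G$ is a pair $(\psi,\Gamma)$, where $\psi:G\to A$ is a morphism to some abelian variety and $\Gamma\subset A(\mathbb C)$ is a subgroup of rank at most $r$. Thus $\psi$ is a homomorphism $\psi_0$ followed by a translation. No bound is imposed on $A$ or on $\psi$.

**Proposition 3.1.1.** *Let $\mathfrak F$ be a bounded collection of pairs $(G,W)$ with $W$ irreducible of dimension $d$, and let $r\geq0$. There is a bounded collection $\mathfrak F'$ of pairs $(G,Z)$ with $\dim Z<d$, having the following property. For every $(G,W)\in\mathfrak F$ and every $r$-datum $(\psi,\Gamma)$ on $G$ with $\dim\langle\psi(W)\rangle>d$, there is $(G,Z)\in\mathfrak F'$ such that*
$$W\cap\psi^{-1}(\Gamma)\subset Z\subset W.\tag{3.1.1}$$

*Proof.* By (B1), we may assume that $\mathfrak F$ consists of the fibres of a flat family $\mathcal W\subset\mathcal G\to T$ with geometrically integral fibres. By Noetherian induction, it suffices to take $T$ irreducible and to treat the fibres over a dense open subset. For this purpose we may replace $T$ by any irreducible variety dominating it.

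So we may assume that $T$ is smooth, and that there is an abelian subscheme $\mathcal B\subset\mathcal G$ whose geometric generic fibre $B_{\bar\eta}$ is generated by $W_{\bar\eta}-W_{\bar\eta}$. All fibre powers of $\mathcal W$ over $T$ are irreducible. Hence $W_t-W_t\subset B_t$ for every $t$.

These objects are defined over a finitely generated extension of $\overline{\mathbb Q}$, say of transcendence degree $\tau$. Fix an integer $k$ so large that
$$(k-r)(d+1)>\dim T+(k+1)d+\tau.\tag{3.1.2}$$
Write $\mathcal W^{k+1}$ and $\mathcal B^k$ for fibre powers over $T$, and consider the proper map
$$\Phi:\mathcal W^{k+1}\to\mathcal B^k,\qquad (w_0,\dots,w_k)\mapsto(w_1-w_0,\dots,w_k-w_0).$$
Its image $V$ is irreducible, is defined over the same field, and has dimension at most $\dim T+(k+1)d$. The geometric generic fibre of $V$ contains
$$0\times\dots\times(W_{\bar\eta}-W_{\bar\eta})\times\dots\times0$$
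for each position of the non-zero factor. Thus $V$ is generating in $\mathcal B^k$.

By Corollary 2.1.2, there is a proper closed subset $\mathcal Y\subset\mathcal W^{k+1}$ containing $\Phi^{-1}\big((\mathcal B^k)^{[>\dim V+\tau]}\big)$. After shrinking $T$, we have $Y_t\neq W_t^{k+1}$ for all $t$.

Now take $t$ and $(\psi,\Gamma)$ as in the statement, and put $\Lambda:=W_t\cap\psi^{-1}(\Gamma)$. We claim that
$$\Lambda^{k+1}\subset Y_t.\tag{3.1.3}$$
Let $w_0,\dots,w_k\in\Lambda$. The $k$ elements $\psi_0(w_i-w_0)$ belong to $\Gamma$. They therefore satisfy a system of relations given by an integral $(k-r)\times k$ matrix $R$ of rank $k-r$. In other words, $\Phi(w_0,\dots,w_k)$ lies in the kernel of the surjective homomorphism
$$R\circ\psi_0^{\times k}:B_t^k\to\psi_0(B_t)^{k-r}.$$
Since $\dim\psi_0(B_t)\geq\dim\langle\psi(W_t)\rangle\geq d+1$, this kernel has codimension at least $(k-r)(d+1)$. By (3.1.2), that exceeds $\dim V+\tau$, and (3.1.3) follows.

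It remains to return from the power to $W_t$. Let $j\geq0$ be the largest integer for which there are $\lambda_0,\dots,\lambda_{j-1}\in\Lambda$ with
$$\{(\lambda_0,\dots,\lambda_{j-1})\}\times W_t^{k+1-j}\not\subset Y_t.$$
Such an integer exists because $Y_t\neq W_t^{k+1}$, and $j\leq k$ by (3.1.3). We can then choose $w_{j+1},\dots,w_k\in W_t$ such that
$$Z:=\{w\in W_t:(\lambda_0,\dots,\lambda_{j-1},w,w_{j+1},\dots,w_k)\in Y_t\}$$
is a proper closed subset of $W_t$. By the maximality of $j$, it contains $\Lambda$.

For each $j$, these sets $Z$ are fibres of the map $\mathcal Y\to\mathcal W^k$ forgetting the $j$-th coordinate. The proper ones lie over the image of $\mathcal W^{k+1}\setminus\mathcal Y$, which is open by flatness. These $k+1$ families do not depend on $(\psi,\Gamma)$, and they give $\mathfrak F'$. ∎

*Remark 3.1.1.* Suppose that all pairs in $\mathfrak F$ have the same $G$, with $\mathcal G=G\times T$. Then $\mathcal B=B\times T$, and we may replace $V$ by the closure of its projection to $B^k$. In place of Corollary 2.1.2 we then need only the Zilber–Pink conjecture for the complex abelian variety $B^k$. This is [OA1] together with the reduction from $\mathbb C$ to $\overline{\mathbb Q}$ of Barroero–Dill ([BD]). The collection $\mathfrak F'$ is again of the same kind.

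(3.2) Iterating the proposition gives the form which we apply to tangencies.

**Corollary 3.2.1.** *Given a bounded collection of pairs $(G,Z)$ and $r\geq0$, there is a constant $M$ with the following property. For every pair and every $r$-datum $(\psi,\Gamma)$ on $G$, the set $Z\cap\psi^{-1}(\Gamma)$ is covered by at most $M$ irreducible closed subsets $W\subset Z$ satisfying*
$$\dim\langle\psi(W)\rangle\leq\dim W.\tag{3.2.1}$$

*Proof.* Use induction on the largest dimension of $Z$. Points satisfy (3.2.1). By (B1), it suffices to treat an irreducible component $W$ of $Z$. If $W$ satisfies (3.2.1), keep it. Otherwise, Proposition 3.1.1 replaces it by a member of a bounded collection of smaller dimension, to which the induction hypothesis applies. ∎

## §4. Mordell–Lang in terms of the canonical volume

(4.1) We first treat all images of a bounded collection at once.

**Theorem 4.1.1.** *Given a bounded collection of pairs $(G,Z)$ and $r\geq0$, there is a constant $c$ such that, for every pair and every $r$-datum $(\psi,\Gamma)$ on $G$, the set $\psi(Z)\cap\Gamma$ is covered by at most $c$ cosets contained in $\psi(Z)$.*

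*Proof.* Again use induction on the dimension, the case of dimension zero being clear. By (B1), assume that $Z=W$ is irreducible of dimension $d>0$. There are three cases.

(a) Suppose that $\dim\langle\psi(W)\rangle>d$. Proposition 3.1.1 gives $Z'\subset W$, in a bounded collection of smaller dimension, with $\psi(W)\cap\Gamma\subset\psi(Z')$. Apply the induction hypothesis to $Z'$.

(b) Suppose that $\dim\psi(W)<d$. Every fibre of $W\to\psi(W)$ is projective of positive dimension, so it meets the ample divisor $W'$ of (B2). Hence $\psi(W')=\psi(W)$. Apply the induction hypothesis to $W'$.

(c) In the remaining case, $d\leq\dim\psi(W)\leq\dim\langle\psi(W)\rangle\leq d$. So $\psi(W)$ is itself a coset. ∎

(4.2) For an irreducible projective variety $X$, let $\operatorname{vol}(X)$ be the volume of the canonical bundle of a desingularization. It is a birational invariant, positive exactly when $X$ is of general type. For a curve of geometric genus $g\geq2$, it equals $2g-2$.

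**Theorem 4.2.1.** (Intrinsic Uniform Mordell–Lang) *For all $d$, $v$ and $r$, there is a constant $c(d,v,r)$ with the following property. Let $A$ be any complex abelian variety, $X\subset A$ an irreducible subvariety of dimension $d$ with $0<\operatorname{vol}(X)\leq v$, and $\Gamma\subset A(\mathbb C)$ a subgroup of rank at most $r$. Then $X\cap\Gamma$ is covered by at most $c(d,v,r)$ cosets contained in $X$.*

*Proof.* By the birational boundedness theorem of Hacon–McKernan, Takayama and Tsuji (see [HM]), there is a projective morphism $\mathcal X\to T$ of schemes of finite type such that every variety of general type of dimension $d$ and volume at most $v$ is birational to a fibre. By resolution of singularities, Noetherian induction and base change, we may assume that $T$ is smooth and that $\mathcal X\to T$ is smooth, with connected fibres and a section.

The relative Albanese map shows that the pairs $(\operatorname{Alb}X_t,Z_t)$, with $Z_t$ the image of $X_t$, form a bounded collection. A birational map $X_t\dashrightarrow X\subset A$ extends to a morphism, since $X_t$ is smooth and $A$ is an abelian variety. It factors through a morphism $\psi:\operatorname{Alb}X_t\to A$, and $X=\psi(Z_t)$. Now apply Theorem 4.1.1. ∎

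(4.3) For curves we can count points on the normalization.

**Theorem 4.3.1.** *For all $g$ and $r$, there is a constant $c(g,r)$ with the following property. Let $C$ be a smooth projective curve of genus $g$, let $f:C\to A$ be a morphism to an abelian variety with $\dim\langle f(C)\rangle\geq2$, and let $\Gamma\subset A(\mathbb C)$ have rank at most $r$. Then*
$$\#f^{-1}(\Gamma)\leq c(g,r).$$

*Proof.* The hypothesis forces $g\geq2$. Curves of genus $g$, embedded in their Jacobians by means of a base point, form a bounded collection, and $f$ extends to a morphism $\psi$ on the Jacobian. Proposition 3.1.1, with $d=1$, places $f^{-1}(\Gamma)$ in a member of a bounded collection of finite sets. ∎

**Corollary 4.3.2.** *Let $g\geq2$.*

(a) *An irreducible curve of geometric genus $g$ in any complex abelian variety contains at most $c(g,0)$ torsion points. Its multiplicity at every point is at most $c(g,0)+2g-2$.*

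(b) *Let $C$ be a smooth projective curve of genus $g$ over a number field $F$, and let $A$ be a quotient of its Jacobian over $F$ with $\dim A\geq2$. Then $\#C(F)\leq c(g,\operatorname{rank}A(F))$.*

*Proof.* (a) Let $f$ be the normalization map. For the first assertion, take $\Gamma=A_{\rm tors}$. For the second, translate the point to $0$. Its multiplicity is
$$\sum_{f(x)=0}(1+\operatorname{ord}_x df).$$
There are at most $c(g,0)$ terms. Moreover $\sum_x\operatorname{ord}_xdf\leq2g-2$, because some invariant form on $A$ pulls back to a non-zero holomorphic form.

(b) If $x_0\in C(F)$, let $f(x)$ be the image of $x-x_0$ in $A$, and take $\Gamma=A(F)$. ∎

## §5. The exceptional set of a divisor

(5.1) In this section, $A$ is an abelian variety of dimension $n$ over any algebraically closed field of characteristic zero, and $D$ is an effective divisor on $A$. For an abelian subvariety $B\subset A$, set
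$$\Sigma_B(D):=\{P\in A:\ P+B\subset D,\ \text{or the divisor}\ D|_{P+B}\ \text{is not reduced}\},$$
and put
$$\Sigma(D):=\bigcup_B\Sigma_B(D).\tag{5.1.1}$$
Thus $\Sigma_0(D)$ is the support of $D$. If $A$ is simple and $D$ is reduced, then $\Sigma(D)=D$.

**Lemma 5.1.1.** *The set $\Sigma_B(D)$ is closed, and its formation commutes with extension of the algebraically closed ground field. If $D$ is reduced, then $\Sigma_B(D)\neq A$.*

*Proof.* The points of $A/B$ whose fibre is not contained in $D$ form a dense open set. Over this set, $D\to A/B$ is proper and flat, so the locus of geometrically reduced fibres is open. The set $\Sigma_B(D)$ is the complement of the inverse image of this locus. If $D$ is reduced, the locus contains the generic point, since the characteristic is zero. ∎

(5.2) To pass from a countable union to a finite one, we use the following consequence of Ax's theorem.

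**Theorem 5.2.1.** (Kirby; [Ki, Theorem 4.6]) *For every algebraic family of subvarieties of $A$, there is a finite set $\mathfrak J$ of proper abelian subvarieties of $A$ with the following property. If $X$ is a member of the family, $L$ is any coset, and $W$ is an irreducible component of $X\cap L$ with $\dim W>\dim X+\dim L-n$, then $W$ lies in a translate of a member of $\mathfrak J$.*

**Proposition 5.2.2.** *For every algebraic family of effective divisors on $A$, there is a finite set $\mathfrak B$ of abelian subvarieties such that every member $D$ satisfies*
$$\Sigma(D)=\bigcup_{B\in\mathfrak B}\Sigma_B(D)\ \cup\bigcup_{\dim E=1}\Sigma_E(D).\tag{5.2.1}$$

*Proof.* Use induction on $n$, the case $n=0$ being trivial. Put $0$ and $A$ into $\mathfrak B$. It then suffices to consider a reduced $D$ and a point $P\notin D$ which lies in some $\Sigma_B(D)$, but in no $\Sigma_E(D)$ with $\dim E=1$. There is a prime divisor $W$ of $P+B$ such that
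$$D|_{P+B}\geq2W.$$

First, $W-W$ generates $B$. Otherwise $W$ would be a translate of an abelian subvariety $B_0\subset B$ of codimension one. Choose an elliptic curve $E$ with $B=B_0+E$. Then $P+E$ meets $W$ and is not contained in $D$. So $D|_{P+E}$ is not reduced, contrary to the choice of $P$.

Next, for a linear subspace $\mathfrak b\subset\operatorname{Lie}A$, put
$$D_{\mathfrak b}:=\{Q\in D:\mathfrak b\subset T_QD\},$$
where $T_QD$ is the Zariski tangent space. As $D$ runs through the family and $\mathfrak b$ through the Grassmannians, the irreducible components of the sets $D_{\mathfrak b}$ lie in finitely many algebraic families. Let $\mathfrak J$ be the finite set given for them by Theorem 5.2.1.

Take $\mathfrak b=\operatorname{Lie}B$. Since $D|_{P+B}\geq2W$, we have $W\subset D_{\mathfrak b}$. Let $X$ be an irreducible component of $D_{\mathfrak b}$ containing $W$. If $X$ were a component of the reduced divisor $D$, then $\mathfrak b$ would be tangent to $X$ at a general point. This would give $X+B=X$, and so $P\in W+B\subset D$. Therefore $\dim X\leq n-2$.

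Since $P\notin X$, the divisor $W$ of $P+B$ is a component of $X\cap(P+B)$. Also
$$\dim W=\dim B-1>\dim X+\dim B-n.$$
Hence $W$ lies in a translate of some $A'\in\mathfrak J$. As $W-W$ generates $B$, we get $B\subset A'$.

For each $A'\in\mathfrak J$, the divisors $D':=(D-P)|_{A'}$ with $P\notin D$ form an algebraic family on $A'$. Add to $\mathfrak B$ the finite set supplied for this family by the induction hypothesis. In our situation $0\in\Sigma_B(D')$. So $0\in\Sigma_{B'}(D')$ for some $B'\subset A'$ which belongs to $\mathfrak B$ or has dimension one. This says that $P\in\Sigma_{B'}(D)$, as required. ∎

We say that $A$ has a *squared elliptic factor* if it has a quotient $E\times E$ with $E$ an elliptic curve. If it has none, then by Poincaré reducibility it has only finitely many one-dimensional abelian subvarieties. Combining Lemma 5.1.1 and Proposition 5.2.2, we obtain

**Corollary 5.2.3.** *If $A$ has no squared elliptic factor and $D$ is reduced, then $\Sigma(D)$ is a proper closed subset of $A$.*

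## §6. Tangencies and the $abc$ inequality with $\varepsilon=0$

(6.1) Let $C$ be a smooth projective complex curve with function field $K$, let $A$ be a complex abelian variety, and let $\mathcal D$ be an effective divisor on $C\times A$. Write $D$ for the induced divisor on $A_{\overline K}$. A morphism $f:C\to A$ is a point of $A(K)$.

Suppose that the graph of $f$ is not contained in $\mathcal D$, and let $m_x(f)$ be their intersection multiplicity over $x\in C$. Define
$$h_{\mathcal D}(f):=\sum_xm_x(f),\qquad N^{(1)}_{\mathcal D}(f):=\#\{x:m_x(f)>0\}.$$
These are the height and the counting function truncated at level one.

**Theorem 6.1.1.** *Let $T$ be a scheme of finite type, $\mathcal C\to T$ a family of smooth projective connected curves, $\mathcal A\to T$ an abelian scheme, and $\mathcal D$ a relative effective Cartier divisor on $\mathcal C\times_T\mathcal A$. There is a constant $M$ such that*
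$$h_{\mathcal D_t}(f)\leq N^{(1)}_{\mathcal D_t}(f)+M\tag{6.1.1}$$
*for every $t\in T(\mathbb C)$ and every $f\in A_t(\mathbb C(C_t))$ outside $\Sigma(D_t)$.*

*Proof.* We may assume that the genus is constant. In genus zero, $f$ is constant and $h_{\mathcal D_t}(f)$ is bounded. So suppose that the genus is positive. After a base change, there is an Abel–Jacobi embedding $\iota:\mathcal C\to\mathcal J$ into the relative Jacobian. Each $f$ has the form $a+\varphi\circ\iota$, with $a\in A_t$ and $\varphi\in\operatorname{Hom}(J_t,A_t)$.

*Step 1. The derivative as a parameter.* Let $T'\to T$ be the vector bundle $\operatorname{Hom}(\operatorname{Lie}\mathcal J,\operatorname{Lie}\mathcal A)$. A point $s=(t,\lambda)\in T'$ defines a foliation by curves on $C_t\times A_t$. It is generated locally by
$$\xi=(v,\lambda(d\iota(v))),$$
where $v$ is a local generator of the tangent sheaf of $C_t$. For $\lambda=d\varphi$, the graph of $f$ and all its translates under $A_t$ are leaves.

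Let $F$ be a local equation of $\mathcal D$. The equations
$$F=\xi F=\dots=\xi^{j-1}F=0$$
define a closed subset $\mathcal Z^{(j)}$ of $T'\times_T\mathcal C\times_T\mathcal A$, independent of the choices of $F$ and $v$. For $s=(t,d\varphi)$, we have
$$(x,f(x))\in Z^{(j)}_s\iff m_x(f)\geq j.\tag{6.1.2}$$
The decreasing sequence $\mathcal Z^{(j)}$ is constant from some index $j_0$ on. Since $f\notin\Sigma_0(D_t)$, all $m_x(f)$ are finite. Hence
$$m_x(f)<j_0\quad\text{for all }t,\ f,\ x.\tag{6.1.3}$$
This is essentially the jet argument of [Bu] and [NW]. It remains to bound the number of points with $m_x(f)\geq2$.

*Step 2. Covering the tangencies.* By means of $\iota$, regard $Z^{(2)}_s$ as a closed subset of $J_t\times A_t$. As $s$ runs through $T'$, these pairs form a bounded collection. Let $M_0$ be the constant of Corollary 3.2.1 for this collection and $r=0$.

Fix $t$ and $f$, drop the index $t$, and put $s=(t,d\varphi)$. Define
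$$\psi:J\times A\to A,\qquad\psi(y,Q):=Q-\varphi(y)-a.$$
On $C\times A$, the zero set of $\psi$ is the graph of $f$. By (6.1.2), the set $Z^{(2)}_s\cap\psi^{-1}(0)$ consists of the points $(x,f(x))$ with $m_x(f)\geq2$.

Corollary 3.2.1, with $\Gamma=0$, covers this set by at most $M_0$ irreducible subvarieties $W\subset Z_s^{(2)}$ satisfying (3.2.1). Discard those which do not meet the graph. For each remaining $W$, the coset $B:=\langle\psi(W)\rangle$ contains $0$. So $B$ is an abelian subvariety, and
$$\dim B\leq\dim W.\tag{6.1.4}$$

*Step 3. No such $W$ dominates $C$.* Suppose that $W$ does. It lies in
$$Y:=\{(x,f(x)+b):x\in C,\ b\in B\}\simeq C\times B.$$
In these coordinates, the graph of $f$ is $C\times\{0\}$, and $\xi$ restricts to $(v,0)$. The graph is not contained in $\mathcal D$, so $\mathcal D|_Y$ is a divisor. It contains $W$, and $\dim W\geq\dim Y-1$ by (6.1.4). Thus $W$ is a component of $\mathcal D|_Y$.

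If $W$ is a multiple component, then passing to the geometric generic fibre over $C$ shows that $D|_{f+B}$ is not reduced. Hence $f\in\Sigma_B(D)$, which is excluded.

So $W$ has multiplicity one, and $F|_Y$ is a reduced equation of $W$ at a general point. Since $\xi F$ vanishes on $W$, the field $(v,0)$ is tangent to $W$. The projection $W\to B$ therefore has positive-dimensional general fibres, which forces $W=C\times W_0$ for some $W_0\subset B$. As $W$ meets $C\times\{0\}$, it contains the whole graph of $f$. This contradicts $W\subset\mathcal D$.

Consequently each $W$ lies over a single point of $C$. At most $M_0$ points have $m_x(f)\geq2$, and by (6.1.3) the inequality (6.1.1) holds with $M=M_0j_0$. ∎

(6.2) For constant divisors, the bound depends only on numerical data.

**Theorem 6.2.1.** (Uniform $abc$) *For all $g$, $n$ and $d$, there is a constant $M(g,n,d)$ with the following property. Let $A$ be a complex abelian variety of dimension $n$, let $D$ be a reduced ample divisor with $D^n=d$, and let $C$ be a smooth projective curve of genus $g$. Then every $f:C\to A$ with $f(C)\not\subset\Sigma(D)$ satisfies*
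$$\deg f^*D\leq\#f^{-1}(D)+M(g,n,d).\tag{6.2.1}$$
*If $A$ is simple, this applies whenever $f(C)\not\subset D$.*

*Proof.* Curves of genus $g$, polarized abelian varieties of given dimension and degree, and effective divisors in the class of the polarization are parametrized by schemes of finite type. So the triples $(C,A,C\times D)$ belong to one family as in Theorem 6.1.1.

Every abelian subvariety of $A_{\overline K}$ is defined over $\mathbb C$. By Lemma 5.1.1, the hypothesis therefore implies that the point $f\in A(K)$ lies outside $\Sigma(D_{\overline K})$, and Theorem 6.1.1 applies. ∎

*Remark 6.2.1.* The exceptional set cannot be made smaller. Let $P\in\Sigma_B(D)\setminus D$, with $D|_{P+B}\geq2W$. Take a smooth complete intersection curve $C\subset B$ through $0$, or $C=B$ if $\dim B=1$, and set $f_N(x):=P+Nx$. These maps pass through $P$, and $f_N^*D\geq2f_N^*W$. Hence
$$\deg f_N^*D-\#f_N^{-1}(D)\geq\deg f_N^*W=N^2\deg f_1^*W\to\infty.$$

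(6.3) Finally we return to Vojta's inequality. Since the canonical class of $A$ is trivial, its form with $\varepsilon=0$ and truncation at level one is (6.3.1) below. We need no normal crossing hypothesis.

**Theorem 6.3.1.** (Vojta's Inequality with $\varepsilon=0$) *For a complex abelian variety $A$, the following are equivalent.*

(a) *$A$ has no squared elliptic factor.*

(b) *For every function field $K=\mathbb C(C)$ and every reduced divisor $D$ on $A_K$, with closure $\mathcal D\subset C\times A$, there are a proper closed subset $\Sigma\subset A_K$ and a constant $M$ such that*
$$h_{\mathcal D}(f)\leq N^{(1)}_{\mathcal D}(f)+M\qquad\text{for all }f\in A(K)\setminus\Sigma.\tag{6.3.1}$$

*Proof.* Assume (a). By Corollary 5.2.3, $\Sigma(D_{\overline K})$ is a proper closed subset. It is Galois stable, and so is defined over $K$. Theorem 6.1.1, with $T$ a point, gives (b).

Conversely, let $\pi:A\to E\times E$ be a surjective homomorphism. Choose a homomorphism $\sigma:E\times E\to A$ with $\pi\sigma=[m]$ for some $m\geq1$. Take $C=E$ and the reduced divisor
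$$D:=\pi^*(E\times\{0\}+\{0\}\times E).$$
For $P\in\ker\pi$ and positive integers $b$ and $N$, put
$$f_{P,b,N}(x):=P+\sigma(Nx,bNx).$$
Every point of $E[N]$ is a double point of $f_{P,b,N}^*D$. Thus $h_{\mathcal D}-N^{(1)}_{\mathcal D}\geq N^2$ at $f_{P,b,N}$.

If (6.3.1) held, then $\Sigma$ would contain $f_{P,b,N}$ for all large $N$. It would therefore contain the whole curve $P+\sigma\{(y,by):y\in E\}$, for every $P$ and $b$. These curves are dense in $A$, a contradiction. ∎

As an application, greatest common divisors are bounded.

**Corollary 6.3.2.** *Suppose that $A$ has no squared elliptic factor. Let $Z\subset A_K$ be a reduced closed subscheme of codimension at least two, with closure $\mathcal Z\subset C\times A$. Then the length of the intersection of $\mathcal Z$ with the graph of $f$ is bounded, for all $f\in A(K)$ outside a proper closed subset.*

*Proof.* Choose reduced divisors $D_1,D_2\supset Z$ without a common component. At a point where the graph meets $\mathcal Z$, let $m_1,m_2\geq1$ be its intersection multiplicities with their closures. The local length is at most $\min(m_1,m_2)\leq m_1+m_2-1$. Now apply (6.3.1) to $D_1+D_2$. ∎

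*Remark 6.3.1.* In Theorem 6.3.1 and Corollary 6.3.2, the ambient abelian variety $J\times A$ is fixed. By Remark 3.1.1, their only arithmetic input is [OA1] together with [BD].

## References

[BD] F. Barroero and G. Dill, On the Zilber–Pink conjecture for complex abelian varieties, Ann. Sci. Éc. Norm. Supér. **55** (2022).

[Bu] A. Buium, Intersection multiplicities on abelian varieties, Math. Ann. **310** (1998).

[CHM] L. Caporaso, J. Harris and B. Mazur, Uniformity of rational points, J. Amer. Math. Soc. **10** (1997).

[CZ] P. Corvaja and U. Zannier, Some cases of Vojta's conjecture on integral points over function fields, J. Algebraic Geom. **17** (2008).

[DGH] V. Dimitrov, Z. Gao and P. Habegger, Uniformity in Mordell–Lang for curves, Ann. of Math. **194** (2021).

[Ga] G. Gao, GCD and ABC inequalities for abelian varieties over function fields, arXiv:2610.20379.

[GGK] Z. Gao, T. Ge and L. Kühne, The uniform Mordell–Lang conjecture, arXiv:2105.15085.

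[HM] C. Hacon and J. McKernan, Boundedness of pluricanonical maps of varieties of general type, Invent. Math. **166** (2006).

[Ki] J. Kirby, The theory of the exponential differential equations of semiabelian varieties, Selecta Math. **15** (2009).

[Ku] L. Kühne, Equidistribution in families of abelian varieties and uniformity, arXiv:2101.10272.

[NW] J. Noguchi and J. Winkelmann, Bounds for curves in abelian varieties, J. reine angew. Math. **572** (2004).

[OA1] OpenAI, The abelian Zilber–Pink conjecture, preprint, September 24, 2026, github.com/openai/math.

[OA2] OpenAI, Effective Zilber–Pink for mixed Shimura varieties, preprint, December 11, 2026, github.com/openai/math.

[Pi] R. Pink, A common generalization of the conjectures of André–Oort, Manin–Mumford, and Mordell–Lang, preprint, 2005.

[Sc] T. Scanlon, Automatic uniformity, Int. Math. Res. Not. (2004).

[St] M. Stoll, Uniform bounds for the number of rational points on hyperelliptic curves of small Mordell–Weil rank, J. Eur. Math. Soc. **21** (2019).

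[Un] Uniform bounds for singularities of curves in abelian varieties, arXiv:2612.13526.

[Vo] P. Vojta, A more general $abc$ conjecture, Int. Math. Res. Not. (1998).

[Ya] K. Yamanoi, Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties, Forum Math. **16** (2004).
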